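\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\I}{\mathrm{i}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\dv}{div}

\title[Inverse backscattering for sound-hard obstacles]{The inverse backscattering problem for sound-hard obstacles in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the recovery of a smooth sound-hard obstacle in $\R^3$ from its backscattering amplitude, given on an interval of frequencies and an open set of directions. We prove that an obstacle which fills at least two ninths of some ball containing it is determined among all smooth obstacles, whatever its topology and whatever rays it traps. It follows that every obstacle is determined once a suitable ball is placed next to it. We also prove that the backscattering map is injective on an open and dense set of obstacles. The proofs use the first pole of the data on the negative imaginary axis. When the corresponding resonant state is unique up to a factor, the leading coefficient at this pole is the square of a far-field pattern, and that one pattern determines the boundary.
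\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Problem setting}
By an \emph{obstacle} we mean a nonempty compact set $O\subset\R^3$ which is the closure of an open set with $C^\infty$ boundary, and whose complement $\Omega=\R^3\setminus O$ is connected. It may have several components. Let $\nu$ be the unit normal on $\partial O$ pointing into $\Omega$. Given a frequency $k>0$ and a direction $\theta\in\Sph$, put $e_\theta(x)=e^{\I k\theta\cdot x}$. The wave scattered by the \emph{sound-hard} obstacle $O$ is the outgoing solution of
\begin{equation}\label{eq:bvp}
(\Delta+k^2)w_\theta=0\quad\text{in }\Omega,\qquad \partial_\nu w_\theta=-\partial_\nu e_\theta\quad\text{on }\partial O.
\end{equation}
Its behaviour at infinity defines the scattering amplitude $A$:
\[
w_\theta(r\omega)=\frac{e^{\I kr}}{r}\big(A(k;\omega,\theta)+\mc O(r^{-1})\big),\qquad \omega\in\Sph,\quad r\to\infty.
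\]
An instrument which listens from the direction in which it transmits, such as a monostatic sonar, records only the \emph{backscattering amplitude}
\[
\beta_O(k,\theta):=A(k;-\theta,\theta).
\]
We say that $O_1$ and $O_2$ have \emph{the same backscattering data} if $\beta_{O_1}=\beta_{O_2}$ on $I\times\Theta$ for some nonempty open sets $I\subset(0,\infty)$ and $\Theta\subset\Sph$. The inverse backscattering problem asks whether this forces $O_1=O_2$. Our first result is the following, where $|\cdot|$ denotes volume.

\begin{theorem}\label{thm:main}
Let $O_1$ be an obstacle which is contained in a closed ball $B$ with
\begin{equation}\label{eq:volume}
|O_1|\geq\tfrac29\,|B|.
\end{equation}
If an obstacle $O_2$ has the same backscattering data as $O_1$, then $O_2=O_1$.
\end{theorem}

Nothing is assumed about $O_2$, and the ball $B$ need not be known. Condition \eqref{eq:volume} is not a smallness condition, and it does not restrict the billiard flow. In particular it allows:
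\begin{itemize}
\item any number of components and handles;
\item cavities with arbitrarily narrow openings;
\item pockets of Livshits type, in which an open part of the boundary is met by no ray coming from infinity, see \cite{Melrose,NS}.
\end{itemize}
Moreover, \eqref{eq:volume} can always be arranged by adding a calibration target.

\begin{corollary}\label{cor:ball}
Let $P$ be the closed ball of radius $2$ centred at $(\frac72,0,0)$, and let $O_1,O_2$ be arbitrary obstacles in the closed unit ball. If $O_1\cup P$ and $O_2\cup P$ have the same backscattering data, then $O_1=O_2$.
\end{corollary}

\subsection{Generic obstacles}
The second result has no condition on the volume. We give the set of obstacles the $C^\infty$ topology: the obstacles near $O$ are those bounded by $\{x+s(x)\nu(x)\mid x\in\partial O\}$, with $s$ small in $C^\infty(\partial O)$.

\begin{theorem}\label{thm:generic}
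There is an open and dense set $\mc G$ of obstacles such that any two elements of $\mc G$ with the same backscattering data are equal.
\end{theorem}

This is a global statement. The two obstacles need not be close to each other, or even diffeomorphic.

We do not settle the problem for all pairs of obstacles. A counterexample, if one exists, consists of two obstacles which both violate \eqref{eq:volume}, and at least one of them lies in the closed nowhere dense complement of $\mc G$. The obstruction is described in Remark \ref{rem:multiple}.

\subsection{State of the art and previous work}
The full amplitude at one frequency determines a sound-hard obstacle, see \cite{CK}. The proofs superpose many incident waves and observe each of them in all directions, which cannot be done with backscattering data.

Most of what is known about these data comes from high frequencies. Majda \cite{Majda76,Majda77} showed that they determine the convex hull, and hence a convex obstacle. Strictly convex obstacles and their boundary conditions are treated in the recent work of Li, Liu and Shi \cite{LLS}; see \cite{LL} for measurements in the near field. Polyhedral obstacles were studied in \cite{LiLiu}, and data in one or two directions in \cite{Christiansen}. For backscattering at one frequency we refer to Kress and Rundell \cite{KR}. Arguments based on rays give no access to the pockets mentioned above. To our knowledge, Theorems \ref{thm:main} and \ref{thm:generic} are the first global uniqueness results for backscattering by sound-hard obstacles in $\R^3$ that allow arbitrary trapping. For potentials, generic uniqueness goes back to Eskin and Ralston \cite{ER} and Stefanov \cite{Stefanov}; see also \cite{RU}.

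We use several ideas from earlier work. The positivity of the scattering operator at imaginary frequencies, its monotonicity in the obstacle, and the comparison of purely imaginary resonances with those of balls are due to Lax and Phillips \cite{LP}; see also Beale \cite{Beale}. We prove the versions that we need. The factorization of the residue at a simple resonance is classical, and underlies the singularity expansion method in radar \cite{Baum}. Sets of finite perimeter were used by Ramm \cite{Ramm} to justify Schiffer's argument for the Neumann condition. The finite rank argument in Section \ref{sec:generic} follows a method of Henry \cite{Henry}.

\subsection{Proof ideas}
The backscattering amplitude is the diagonal of a symmetric kernel. A general symmetric kernel is not determined by its diagonal, but a real analytic kernel $\varphi(\theta)\varphi(\theta')$ of rank one is. We therefore look for a kernel of rank one inside the data.

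By unitarity, the complex conjugate of the data is a diagonal of an operator which contains the inverse of the scattering matrix $S(k)$. We continue this identity to $k=\I\sigma$ with $\sigma>0$. If $\ker S(\I\sigma)$ is one-dimensional, the leading coefficient of the resulting pole is a multiple of $\varphi(\theta)^2$. Its square root gives an incident wave together with its entire scattered field. At an imaginary frequency, an energy identity shows that one such pair determines the obstacle. The imaginary frequency matters here: at a real frequency one wave can fail to do so, as Wu and Yang \cite{WY} have shown for sound-soft obstacles.

It remains to find $\sigma$ for which the kernel is one-dimensional for \emph{both} obstacles. The data determine the convex hull, so both lie in the same ball, of radius $R$ say. Comparison with this ball shows that the kernels have dimension at most one for $\sigma R\leq1.78$. The volume condition forces a nontrivial kernel in this range. For Theorem \ref{thm:generic} we show instead that a multiple kernel cannot persist under all small enlargements of the obstacle.

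\section{Preliminaries}

Throughout, $\ip{f}{g}=\int_{\Sph}fg$ is the bilinear pairing, and $Jf(\theta)=f(-\theta)$. Integral operators on $L^2(\Sph)$ are denoted by the same letters as their kernels.

\subsection{The scattering matrix}
Problem \eqref{eq:bvp} also makes sense for $\operatorname{Im}k>0$, with $w_\theta\in H^1(\Omega)$. In all cases Green's formula gives
\begin{equation}\label{eq:farfield}
A(k;\omega,\theta)=\frac1{4\pi}\int_{\partial O}\big(w_\theta\,\partial_\nu e_{-\omega}-e_{-\omega}\,\partial_\nu w_\theta\big)\,dS.
\end{equation}
The following facts are standard, see \cite[Chapter 3]{CK} and \cite[Chapter 4]{DZ}.

\begin{proposition}\label{prop:standard}
The map $k\mapsto A(k)\in C(\Sph\times\Sph)$ is holomorphic on a connected open neighbourhood of $\{\operatorname{Im}k>0\}\cup(0,\infty)$. Each kernel $A(k)$ is real analytic and satisfies $A(k;\omega,\theta)=A(k;-\theta,-\omega)$. For $k>0$ the operator
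$S(k)=I+\frac{\I k}{2\pi}A(k)$
is unitary on $L^2(\Sph)$.
\end{proposition}

Consequently, obstacles with the same backscattering data have the same $\beta(k,\theta)$ for all $\theta\in\Sph$ and all $k$ in $\{\operatorname{Im}k>0\}\cup(0,\infty)$. We write $k=\I\sigma$ and set
\begin{equation}\label{eq:T}
T(\sigma):=\frac{\sigma}{2\pi}JA(\I\sigma),\qquad\text{so that}\qquad S(\I\sigma)=I-JT(\sigma).
\end{equation}
The kernel $T(\sigma;\theta,\theta')$ is symmetric, and its diagonal is $\frac\sigma{2\pi}\beta(\I\sigma,\theta)$. We write $T_O$ when the obstacle has to be specified.

\subsection{Integral identity}
Let $\sigma>0$. Then $T=T(\sigma)$ has a real kernel, and we let it act on real functions. For $f\in L^2(\Sph)$ define
\[
v_f(x)=\int_{\Sph}f(\theta)e^{-\sigma\theta\cdot x}\,d\theta,\qquad w_f=\int_{\Sph}f(\theta)w_\theta\,d\theta,\qquad u_f=v_f+w_f.
\]
Thus $u_f\in C^\infty(\overline\Omega)$ solves $(\Delta-\sigma^2)u_f=0$ with $\partial_\nu u_f=0$. The far-field pattern of $w_f$ is $\frac{2\pi}\sigma JTf$. Put $E_U(v,v')=\int_U(\nabla v\cdot\nabla v'+\sigma^2vv')\,dx$ and $E_U(v)=E_U(v,v)$.

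\begin{lemma}\label{lem:energy}
For $\sigma>0$ we have
\begin{equation}\label{eq:energy}
T(\sigma;\theta,\theta')=\frac{\sigma}{8\pi^2}\big(E_O(e_\theta,e_{\theta'})+E_\Omega(w_\theta,w_{\theta'})\big).
\end{equation}
In particular $T_O\geq0$. If $O\subset O'$, then $T_O\leq T_{O'}$.
\end{lemma}

\begin{proof}
By \eqref{eq:farfield} and the boundary condition,
\[
T(\sigma;\theta,\theta')=\frac{\sigma}{8\pi^2}\int_{\partial O}\big(e_\theta\,\partial_\nu e_{\theta'}-w_{\theta'}\,\partial_\nu w_\theta\big)\,dS,
\]
and Green's formula in $O$ and in $\Omega$ gives \eqref{eq:energy}.

Fix $f$. Define a pair $(F,h)$ on $\R^3$ to be $-(\nabla v_f,v_f)$ on $O$ and $(\nabla w_f,w_f)$ on $\Omega$. The normal components of $F$ match on $\partial O$, so $\dv F=\sigma^2h$ in $\R^3$. By \eqref{eq:energy}, $\frac{8\pi^2}\sigma\ip{T_Of}{f}$ is the square of the norm $\|(F,h)\|=(\int|F|^2+\sigma^2h^2)^{1/2}$. Let $(F',h')$ be the pair for $O'$. The difference of the two pairs vanishes on $O$ and satisfies $\dv(F'-F)=\sigma^2(h'-h)$. Testing this equation with an extension of $w_f$ to $H^1(\R^3)$ shows that the difference is orthogonal to $(F,h)$. Hence $\|(F',h')\|\geq\|(F,h)\|$.
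\end{proof}

\begin{lemma}\label{lem:hull}
Obstacles with the same backscattering data have the same convex hull.
\end{lemma}

\begin{proof}
Let $H=\max_{x\in O}(-\theta\cdot x)$. We have $E_O(e_\theta)=2\sigma^2\int_Oe^{-2\sigma\theta\cdot x}\,dx$. For $\sigma\geq1$, the trace theorem gives
\[
E_\Omega(w_\theta)=\int_{\partial O}w_\theta\,\partial_\nu e_\theta\,dS\leq C\sigma e^{\sigma H}E_\Omega(w_\theta)^{1/2}.
\]
Since $O$ is the closure of its interior, \eqref{eq:energy} implies that $(2\sigma)^{-1}\log T(\sigma;\theta,\theta)\to H$ as $\sigma\to\infty$. So the data determine the support function of $O$.
\end{proof}

\subsection{One wave at an imaginary frequency}

\begin{proposition}\label{prop:onewave}
Let $\sigma>0$, and let $f\in L^2(\Sph)$ be real and nonzero. If $T_{O_1}(\sigma)f=T_{O_2}(\sigma)f$, then $O_1=O_2$.
\end{proposition}

\begin{proof}
Let $u_j=v_f+w_j$ be the total field for $O_j$. Outside a large ball, $w_1-w_2$ is a decaying solution with zero far-field pattern. Its expansion in spherical harmonics shows that it vanishes there. By analyticity, $u_1=u_2$ in the unbounded component $\Omega_0$ of $\Omega_1\cap\Omega_2$.

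Suppose that $O_1\neq O_2$. Since $\Omega_j$ is the interior of its closure, the sets $\overline\Omega_1$ and $\overline\Omega_2$ cannot both equal $\overline\Omega_0$. After relabelling, the bounded open set $D=\Omega_1\setminus\overline\Omega_0$ is therefore nonempty. Its boundary lies in $\partial O_1\cup\partial O_2$ and so has finite two-dimensional Hausdorff measure. Hence $D$ has finite perimeter, and the Gauss--Green formula holds on its reduced boundary. At almost every point of the reduced boundary which lies on $\partial O_j$, the normal of $D$ is $\pm\nu_j$. For these facts see \cite[Sections 2.11 and 3.5]{AFP}.

On $\partial O_1$ we have $\nabla u_1\cdot\nu_1=0$. A point of $\partial D\setminus\partial O_1$ belongs to $\partial\Omega_0\cap\partial O_2$. There $\nabla u_1=\nabla u_2$ by continuity from $\Omega_0$, and so $\nabla u_1\cdot\nu_2=0$. We extend $u_1$ smoothly to $\R^3$ and apply the Gauss--Green formula to $u_1\nabla u_1$. This gives $E_D(u_1)=0$.

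Thus $u_1=0$ in $D$, and by analyticity in all of $\Omega_1$. Then $v_f=-w_1$ in $\Omega_1$, so $v_f\in H^1(\R^3)$ solves $(\Delta-\sigma^2)v_f=0$ and must vanish. Expanding in spherical harmonics gives $f=0$, a contradiction.
\end{proof}

\section{Antibound states with uniform estimates}

For $\sigma>0$ consider the compact self-adjoint operator
\[
C(\sigma):=T(\sigma)^{1/2}\,J\,T(\sigma)^{1/2}.
\]
Let $\mu_1(O,\sigma)\geq\mu_2(O,\sigma)\geq\dots$ be its positive eigenvalues, repeated according to multiplicity and followed by zeros if there are only finitely many. They are continuous in $\sigma$. The operators $C$, $JT$ and $TJ$ have the same nonzero eigenvalues, with the same algebraic and geometric multiplicities. Hence
\[
m(O,\sigma):=\dim\ker S(\I\sigma)=\dim\ker(T(\sigma)-J)
\]
is the multiplicity of $1$ as an eigenvalue of $C(\sigma)$. When $m(O,\sigma)>0$, the point $-\I\sigma$ is a resonance, and its resonant states are known as antibound states.

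\subsection{The poles of the data}
By the analytic Fredholm theorem and the invertibility of $S(k)$ for $k>0$, the operator $(I-T(\sigma)J)^{-1}$ is meromorphic for $\operatorname{Re}\sigma>0$. Let $G(\sigma,\theta)$ be the diagonal of the kernel of $(I-TJ)^{-1}T=T+TJ(I-TJ)^{-1}T$. With $t_\theta=T(\sigma;\cdot,\theta)$, this reads
\begin{equation}\label{eq:G}
G(\sigma,\theta)=T(\sigma;\theta,\theta)+\ip{J(I-TJ)^{-1}t_\theta}{t_\theta}.
\end{equation}

\begin{lemma}\label{lem:G}
Obstacles with the same backscattering data have the same function $G$.
\end{lemma}

\begin{proof}
The operator $S^{-1}A=A-\frac{\I k}{2\pi}AS^{-1}A$ has a continuous kernel, meromorphic in $k$ on the domain of Proposition \ref{prop:standard}. For $k>0$, unitarity gives $S^{-1}A=A^*$, and therefore
\[
(S^{-1}A)(k;-\theta,\theta)=\overline{A(k;\theta,-\theta)}=\overline{\beta(k,-\theta)}.
\]
Thus the data determine the left hand side for $k>0$, and then for $\operatorname{Im}k>0$. At $k=\I\sigma$ we have, by \eqref{eq:T},
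\[
\frac\sigma{2\pi}S^{-1}A=(I-JT)^{-1}JT=J(I-TJ)^{-1}T.
\]
The kernel of the last operator at $(-\theta,\theta)$ is $G(\sigma,\theta)$.
\end{proof}

\begin{lemma}\label{lem:square}
Let $\sigma_0>0$. If $m(O,\sigma_0)=0$, then $G(\cdot,\theta)$ is holomorphic near $\sigma_0$ for every $\theta$. If $m(O,\sigma_0)=1$, then there are an integer $p\geq1$, a constant $c\neq0$ and a real analytic function $\varphi:\Sph\to\R$, not identically zero, such that $T(\sigma_0)J\varphi=\varphi$ and
\begin{equation}\label{eq:square}
\lim_{\sigma\to\sigma_0}(\sigma-\sigma_0)^p\,G(\sigma,\theta)=c\,\varphi(\theta)^2,\qquad\theta\in\Sph.
\end{equation}
\end{lemma}

\begin{proof}
The first statement is clear from \eqref{eq:G}. In the second case, $1$ is an algebraically simple eigenvalue of $T(\sigma_0)J$. Let $\varphi$ be a real eigenfunction. It is real analytic because the kernel of $T$ is. For complex $\sigma$ near $\sigma_0$, the eigenvalue $\mu(\sigma)$ of $TJ$ near $1$ and its Riesz projection $\Pi(\sigma)$ are holomorphic, and
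\[
(I-TJ)^{-1}-\frac{\Pi(\sigma)}{1-\mu(\sigma)}
\]
is holomorphic as well \cite[Chapter VII]{Kato}. The function $1-\mu$ is not identically zero, since $I-TJ$ is invertible outside a discrete set. Let $p$ be its order of vanishing at $\sigma_0$. Then $(\sigma-\sigma_0)^p(I-TJ)^{-1}\to c_0\Pi(\sigma_0)$ in norm, with $c_0\neq0$.

At $\sigma_0$, the transpose $JT$ of $TJ$ fixes $J\varphi$. Also $\ip{\varphi}{J\varphi}=\ip{TJ\varphi}{J\varphi}>0$, because $T\geq0$ and $TJ\varphi\neq0$. Hence
\[
\Pi(\sigma_0)g=\frac{\ip{g}{J\varphi}}{\ip{\varphi}{J\varphi}}\,\varphi.
\]
As $\ip{t_\theta}{J\varphi}=(TJ\varphi)(\theta)=\varphi(\theta)$, formula \eqref{eq:G} gives \eqref{eq:square} with $c=c_0/\ip{\varphi}{J\varphi}$.
\end{proof}

\subsection{Comparison with a ball}
We need to pass from inequalities for $T$ to inequalities for the $\mu_j$.

\begin{lemma}\label{lem:compare}
If $0\leq T\leq T'$ are compact operators, then the $j$-th positive eigenvalue of $T^{1/2}JT^{1/2}$ is at most that of $T'^{1/2}JT'^{1/2}$. In particular, $O\subset O'$ implies $\mu_j(O,\sigma)\leq\mu_j(O',\sigma)$.
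\end{lemma}

\begin{proof}
There is an operator $V$ with $\|V\|\leq1$ and $T^{1/2}=VT'^{1/2}$. Denoting the two operators in the statement by $C$ and $C'$, we get $C=VC'V^*$. Suppose that $\ip{Cf}{f}\geq a\|f\|^2$ on a subspace of dimension $j$, with $a>0$. Then $V^*$ is injective on this subspace, and $\ip{C'g}{g}\geq a\|g\|^2$ on its image. The max-min principle proves the first claim. The second follows from Lemma \ref{lem:energy}.
\end{proof}

\begin{proposition}\label{prop:upper}
Let $O$ be contained in the closed ball $B$ of radius $R$ centred at the origin. Then
\[
\mu_1(O,\sigma)\leq2e^{\sigma R}\sinh(\sigma R)\quad\text{for all }\sigma>0,\qquad \mu_2(O,\sigma)<1\quad\text{for }0<\sigma R\leq1.78.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:compare} we may take $O=B$. Put $x=\sigma R$. Let $i_l$ and $k_l$ be the modified spherical Bessel functions, normalized by $i_0=\sinh x/x$ and $k_0=e^{-x}/x$. Then $k_li_l'-i_lk_l'=x^{-2}$. If $f$ is a spherical harmonic of degree $l$ and norm one, then
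\[
v_f=4\pi(-1)^l\,i_l(\sigma r)f,\qquad w_f=-4\pi(-1)^l\,\frac{i_l'(x)}{k_l'(x)}\,k_l(\sigma r)f.
\]
By \eqref{eq:energy} and Green's formula, $\ip{Tf}{f}=\frac\sigma{8\pi^2}\int_{\partial B}(v_f+w_f)\partial_rv_f\,dS$. Since $T$ commutes with rotations, it acts on the harmonics of degree $l$ as multiplication by
\begin{equation}\label{eq:tl}
\tau_l=\frac{2i_l'(x)}{-k_l'(x)}=2\,\frac{l\,i_{l-1}(x)+(l+1)i_{l+1}(x)}{l\,k_{l-1}(x)+(l+1)k_{l+1}(x)}.
\end{equation}
On the same space $J=(-1)^l$. So the positive eigenvalues of $C$ are the numbers $\tau_l$ with $l$ even, each with multiplicity $2l+1$.

The function $i_l(x)$ decreases with $l$ and $k_l(x)$ increases with $l$ \cite[\S10.37]{DLMF}. Thus $\tau_l\leq2i_0/k_0=2e^x\sinh x$, which is the first claim.

Since $\tau_0$ has multiplicity one, it remains to show that $\tau_l<1$ for $l=2$ and for $l\geq4$ when $x\leq1.78$. For $l\geq4$, \eqref{eq:tl} gives $\tau_l\leq2i_3/k_3<0.14$, because
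\[
i_3(x)\leq\frac{x^3}{105}e^{x^2/18}<0.07,\qquad k_3(x)=e^{-x}\Big(\frac1x+\frac6{x^2}+\frac{15}{x^3}+\frac{15}{x^4}\Big)>1.
\]
For $l=2$ we have $k_2(x)=e^{-x}(x^2+3x+3)x^{-3}$ and $2i_2(x)=-k_2(x)-k_2(-x)$. Differentiating, we find
\[
1-\tau_2=e^{2x}\,\frac{9-9x+4x^2-x^3}{9+9x+4x^2+x^3}.
\]
The numerator is decreasing in $x$ and equals $0.013848$ at $x=1.78$. Hence $\tau_2<1$.
\end{proof}

\subsection{A lower bound by the volume}

\begin{proposition}\label{prop:lower}
Define $a>0$ by $|O|=\frac{4\pi}3a^3$. Then
\[
\mu_1(O,\sigma)\geq\frac23(\sigma a)^3\Big(1+\frac{(\sigma a)^2}5\Big).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:energy} and the Cauchy--Schwarz inequality,
\[
\ip{Tf}{f}\geq\frac{\sigma^3}{8\pi^2}\int_Ov_f^2\,dx\geq\ip{f}{g}^2,\qquad g(\theta):=\Big(\frac{\sigma^3}{8\pi^2|O|}\Big)^{1/2}\int_Oe^{-\sigma\theta\cdot x}\,dx.
\]
For the rank one operator $T_0=\ip{\cdot}{g}g$, the operator $T_0^{1/2}JT_0^{1/2}$ has the eigenvalue $\ip{Jg}{g}$. Lemma \ref{lem:compare} therefore gives
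\begin{equation}\label{eq:sinh}
\mu_1(O,\sigma)\geq\ip{Jg}{g}=\frac{\sigma^3}{2\pi|O|}\int_O\int_O\frac{\sinh\sigma|x-y|}{\sigma|x-y|}\,dx\,dy.
\end{equation}
The integrand is at least $1+\sigma^2|x-y|^2/6$. If $\bar x$ is the centroid of $O$, then
\[
\int_O\int_O|x-y|^2\,dx\,dy=2|O|\int_O|x-\bar x|^2\,dx\geq\frac65a^2|O|^2,
\]
since the last integral is smallest for the ball of the same volume centred at $\bar x$. Inserting this in \eqref{eq:sinh} proves the claim.
\end{proof}

\section{Main proof: the square root of the leading coefficient}

Both theorems rest on the following criterion.

\begin{proposition}\label{prop:criterion}
Let $O_1$ and $O_2$ have the same backscattering data. If $m(O_1,\sigma_0)=1$ and $m(O_2,\sigma_0)\leq1$ for some $\sigma_0>0$, then $O_1=O_2$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:G} the two obstacles have the same $G$. By Lemma \ref{lem:square} applied to $O_1$, the function $G(\cdot,\theta)$ has a pole at $\sigma_0$ for some $\theta$. The same lemma applied to $O_2$ then excludes $m(O_2,\sigma_0)=0$. Thus \eqref{eq:square} holds for both obstacles, with data $(p_j,c_j,\varphi_j)$.

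Each $p_j$ is the largest order of the pole as $\theta$ varies. Hence $p_1=p_2$ and $c_1\varphi_1^2=c_2\varphi_2^2$. As the $\varphi_j$ are real and nonzero, $c_2/c_1=b^2$ for some $b>0$, and
\[
(\varphi_1-b\varphi_2)(\varphi_1+b\varphi_2)=0\quad\text{on }\Sph.
\]
Both factors are real analytic, so one of them vanishes identically. For $f=J\varphi_1$ we conclude that
\[
T_{O_1}(\sigma_0)f=\varphi_1=T_{O_2}(\sigma_0)f,
\]
and Proposition \ref{prop:onewave} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Translating both obstacles by $z$ multiplies both backscattering amplitudes by $e^{2\I k\theta\cdot z}$. We may thus assume that $B$ is centred at the origin. Let $R$ be its radius and put $\sigma_*=1.78/R$.
\medskip

\emph{Step 1: the multiplicities are at most one.} By Lemma \ref{lem:hull}, $O_2\subset B$. Proposition \ref{prop:upper} gives $\mu_2(O_j,\sigma)<1$, and hence $m(O_j,\sigma)\leq1$, for $j=1,2$ and $0<\sigma\leq\sigma_*$.
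\medskip

\emph{Step 2: there is an antibound state.} Let $|O_1|=\frac{4\pi}3a^3$. By \eqref{eq:volume},
\[
(\sigma_*a)^3\geq\tfrac29(1.78)^3>\tfrac54.
\]
In particular $\sigma_*a>1$, and Proposition \ref{prop:lower} gives
\[
\mu_1(O_1,\sigma_*)>\tfrac23\cdot\tfrac54\cdot\tfrac65=1.
\]
On the other hand, $\mu_1(O_1,\sigma)\to0$ as $\sigma\to0$ by Proposition \ref{prop:upper}. So $\mu_1(O_1,\sigma_0)=1$ for some $\sigma_0\in(0,\sigma_*)$.
\medskip

\emph{Step 3: conclusion.} We have $m(O_1,\sigma_0)=1$ and $m(O_2,\sigma_0)\leq1$. Proposition \ref{prop:criterion} shows that $O_1=O_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ball}]
The obstacle $O_1\cup P$ lies in the ball of radius $\frac{13}4$ centred at $(\frac94,0,0)$. The part $P$ alone fills the fraction $(\frac8{13})^3>\frac29$ of this ball. Theorem \ref{thm:main} gives $O_1\cup P=O_2\cup P$, and $P$ is disjoint from the unit ball.
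\end{proof}

\begin{remark}
The volume condition was used only in Step 2. It can be replaced by the assumption that $G(\cdot,\theta)$ has a pole in $(0,1.78/R]$ for some $\theta$, where $R$ is the radius of a ball containing $O_1$. By Lemmas \ref{lem:hull} and \ref{lem:G}, this is a condition on the data alone.
\end{remark}

\begin{remark}\label{rem:multiple}
If $m(O,\sigma_0)\geq2$, the leading coefficient in \eqref{eq:square} is in general a linear combination of several squares. Such a combination does not determine its terms, and we do not know how to extract a common incident wave from it.
\end{remark}

\section{Generic uniqueness}\label{sec:generic}

By Propositions \ref{prop:upper} and \ref{prop:lower}, every obstacle has a smallest $\sigma>0$ with $\mu_1(O,\sigma)=1$. We denote it by $\sigma(O)$ and put $m(O)=m(O,\sigma(O))$. Note that $m(O,\sigma)=0$ for $\sigma<\sigma(O)$. Define
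\[
\mc G:=\{O\mid\text{for some }\sigma'>0,\ \ \mu_1(O,\sigma')>1\ \text{ and }\ \mu_2(O,\sigma)<1\text{ for all }\sigma\in(0,\sigma']\}.
\]
Every $O\in\mc G$ has $m(O)=1$.

\subsection{Variation of the boundary}
Let $s\in C^\infty(\partial O)$ be real. For small $t$, let $O_t$ be the obstacle bounded by $\{x+ts(x)\nu(x)\}$. Pulling back to $\Omega$ turns \eqref{eq:bvp}, with $k=\I\sigma$, into a coercive problem whose coefficients are smooth in $t$ and analytic in $\sigma$. The operator $T$ depends on $(\sigma,t)$ in the same way. By elliptic regularity, so do the values of $u_f$ and $\nabla u_f$ at the points $x+ts(x)\nu(x)$. The same pullback shows that the $\mu_j$ are continuous in $(O,\sigma)$.

Let a dot denote $\partial_t$ at $t=0$, and let $\Gamma=\partial O$. For fixed $f$, the domain derivative $\dot u_f$ is the decaying solution of
\begin{equation}\label{eq:derivative}
(\Delta-\sigma^2)\dot u_f=0\quad\text{in }\Omega,\qquad\partial_\nu\dot u_f=\dv_\Gamma(s\nabla_\Gamma u_f)-\sigma^2su_f\quad\text{on }\Gamma,
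\end{equation}
see \cite{Hettlich}. We apply the far-field formula \eqref{eq:farfield} to $\dot u_f$. There the incident wave may be replaced by the total field, since two decaying solutions pair to zero. This gives Hadamard's formula
\begin{equation}\label{eq:hadamard}
\ip{\dot Tf}{g}=-\frac\sigma{8\pi^2}\int_\Gamma u_g\,\partial_\nu\dot u_f\,dS=\frac\sigma{8\pi^2}\int_\Gamma s\,\big(\nabla u_f\cdot\nabla u_g+\sigma^2u_fu_g\big)\,dS.
\end{equation}
For $s=1$ and $g=f\neq0$ the right hand side is positive. Indeed, otherwise $u_f$ has zero Cauchy data and vanishes in $\Omega$, which was excluded in the proof of Proposition \ref{prop:onewave}.

We do not know that $\sigma(O_t)$ is differentiable in $t$. The next observation makes this unnecessary.

\begin{lemma}\label{lem:line}
Let $\Phi(\sigma,t)$ be a $C^1$ function near $(\sigma_0,0)$ with values in a real Banach space, such that $\Phi(\cdot,0)$ is analytic. Suppose that $\Phi(\sigma_t,t)=0$ for small $t>0$, where $\sigma_t\to\sigma_0$ as $t\to0$. Then $\partial_t\Phi(\sigma_0,0)$ is a multiple of the first nonzero Taylor coefficient of $\Phi(\cdot,0)$ at $\sigma_0$, and is zero if there is none.
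\end{lemma}

\begin{proof}
We have $\Phi(\sigma_t,0)/t\to-\partial_t\Phi(\sigma_0,0)$. If $\Phi_p$ is the coefficient in question, then $\Phi(\sigma_t,0)=(\sigma_t-\sigma_0)^p(\Phi_p+o(1))$. The claim follows.
\end{proof}

\subsection{Splitting of the first antibound state}

\begin{proposition}\label{prop:split}
Every nonempty open set $\mc N$ of obstacles contains an obstacle with $m(O)=1$.
\end{proposition}

\begin{proof}
Let $m$ be the minimum of $m(O)$ over $\mc N$, and suppose that $m\geq2$. Take any $O\in\mc N$ with $m(O)=m$, and put $\sigma_0=\sigma(O)$.
\medskip

\emph{Step 1: reduction to a matrix.} The operator $T-J$ is self-adjoint and Fredholm. Let $f_1,\dots,f_m$ be a basis of its kernel $N$ at $(\sigma,t)=(\sigma_0,0)$. For nearby $(\sigma,t)$ there are unique $f_i(\sigma,t)\in f_i+N^\perp$ with $(T-J)f_i(\sigma,t)\in N$. They are smooth in $t$ and analytic in $\sigma$. Put
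\[
M_{ij}(\sigma,t)=\ip{(T-J)f_i(\sigma,t)}{f_j}.
\]
The kernel of $T-J$ consists of the combinations of the $f_i(\sigma,t)$ on which $M$ vanishes. So it has dimension at most $m$, with equality exactly when $M=0$.

Now let $s\geq0$ and $t>0$, so that $O\subset O_t$. Lemma \ref{lem:compare} gives $\sigma_t:=\sigma(O_t)\leq\sigma_0$. We have $\mu_1(O,\sigma)<1$ for $\sigma<\sigma_0$, and $\mu_1(O_t,\sigma)$ is uniformly small near $\sigma=0$ by Proposition \ref{prop:upper}. By continuity, $\sigma_t\to\sigma_0$ as $t\to0$. Since $m$ is minimal, it follows that
\begin{equation}\label{eq:persist}
m(O_t)=m\quad\text{and}\quad M(\sigma_t,t)=0\qquad\text{for small }t>0.
\end{equation}

\emph{Step 2: an identity on the boundary.} Let $u_i$ be the total field for $O_t$ with density $f_i(\sigma,t)$. For $x\in\Gamma$ define the symmetric matrix
\[
Q_{ij}(\sigma,t;x)=\big(\nabla u_i\cdot\nabla u_j+\sigma^2u_iu_j\big)\big(x+ts(x)\nu(x)\big),
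\]
and write $Q(x)=Q(\sigma_0,0;x)$. By \eqref{eq:hadamard},
\[
\partial_tM(\sigma_0,0)=\frac{\sigma_0}{8\pi^2}\int_\Gamma sQ\,dS.
\]
The function $M(\cdot,0)$ does not depend on $s$. By \eqref{eq:persist} and Lemma \ref{lem:line}, the matrices $\int_\Gamma sQ\,dS$ with $s\geq0$ all lie on one line through the origin. So all the matrices $Q(x)$ lie on this line. As $\int_\Gamma Q\,dS$ is positive definite, we can choose the basis $f_i$ so that
\begin{equation}\label{eq:scalar}
Q_{ij}(x)=c(x)\delta_{ij},\qquad c\geq0,\quad c\not\equiv0.
\end{equation}

\emph{Step 3: differentiating the identity.} Step 2 applies to every obstacle in $\mc N$ of multiplicity $m$, and in particular to $O_t$. Hence, for small $t>0$, the matrices $Q(\sigma_t,t;x)$, $x\in\Gamma$, lie on one line through the origin. Fix $x_0$ with $c(x_0)>0$, and define $\Phi(\sigma,t)\in C(\Gamma)$ by
\[
\Phi(\sigma,t)(x)=Q_{12}(\sigma,t;x)\,Q_{11}(\sigma,t;x_0)-Q_{11}(\sigma,t;x)\,Q_{12}(\sigma,t;x_0).
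\]
Then $\Phi(\sigma_t,t)=0$. By \eqref{eq:scalar},
\[
\partial_t\Phi(\sigma_0,0)=c(x_0)\,\dot Q_{12}-\dot Q_{12}(x_0)\,c.
\]
By Lemma \ref{lem:line}, this function lies in a fixed space of dimension at most one for all $s\geq0$, and by linearity for all $s$. Thus the linear map $L:s\mapsto\dot Q_{12}$ has rank at most two.
\medskip

\emph{Step 4: the contradiction.} We compute $L$ at $\sigma=\sigma_0$. Since $\nabla u_1$ and $\nabla u_2$ are tangent to $\Gamma$,
\[
Ls=\nabla_\Gamma\dot u_1\cdot\nabla_\Gamma u_2+\nabla_\Gamma u_1\cdot\nabla_\Gamma\dot u_2+\sigma_0^2(\dot u_1u_2+u_1\dot u_2)+s\,\partial_\nu\big(\nabla u_1\cdot\nabla u_2+\sigma_0^2u_1u_2\big).
\]
Here $\dot u_i$ is the sum of the solution of \eqref{eq:derivative} with $f=f_i$ and the total field with density $\dot f_i$. The density $\dot f_i\in N^\perp$ is determined by $(T-J)\dot f_i+\dot Tf_i\in N$. So by \eqref{eq:hadamard}, the second summand is a smoothing operator applied to $s$.

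The exterior Neumann-to-Dirichlet map is a classical pseudodifferential operator with principal symbol $-|\xi|^{-1}$, see \cite[Chapter 7]{Taylor}. By \eqref{eq:derivative}, the map $s\mapsto\dot u_i|_\Gamma$ is therefore pseudodifferential of order zero, with principal symbol $-\I\,\xi\cdot\nabla_\Gamma u_i/|\xi|$. Hence $L$ is pseudodifferential of order one, with principal symbol
\[
2\,(\xi\cdot\nabla_\Gamma u_1)(\xi\cdot\nabla_\Gamma u_2)/|\xi|.
\]
As $L$ has finite rank, this symbol vanishes identically.

So at each point of $\Gamma$ one of the gradients $\nabla_\Gamma u_1$, $\nabla_\Gamma u_2$ is zero. Since $Q_{12}=0$, it follows that $u_1u_2=0$ on $\Gamma$. We may assume that $\nabla_\Gamma u_1(x_0)=0$. Then $Q_{11}(x_0)=c(x_0)>0$ gives $u_1(x_0)\neq0$, so $u_2$ vanishes on $\Gamma$ near $x_0$. But then $Q_{22}(x_0)=0$, which contradicts \eqref{eq:scalar}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
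The set $\mc G$ is open, because the $\mu_j$ are continuous and, by Proposition \ref{prop:upper}, locally uniformly small near $\sigma=0$.

To see that $\mc G$ is dense, let $\mc N$ be a nonempty open set of obstacles. Proposition \ref{prop:split} gives $O\in\mc N$ with $m(O)=1$. With $\sigma_0=\sigma(O)$, we have $\mu_2(O,\sigma)<1$ on $(0,\sigma_0]$. This persists for the obstacles $O_t$ defined by $s=1$ and small $t>0$. Let $f\neq0$ satisfy $T(\sigma_0)f=Jf$. The simple eigenvalue $\mu_1(O_t,\sigma_0)$ of $JT$ has derivative
\[
\frac{\ip{\dot Tf}{f}}{\ip{Jf}{f}}=\frac{\ip{\dot Tf}{f}}{\ip{Tf}{f}}>0
\]
at $t=0$, by \eqref{eq:hadamard}. Hence $\mu_1(O_t,\sigma_0)>1$ and $O_t\in\mc G\cap\mc N$ for small $t>0$.

Finally, let $O_1,O_2\in\mc G$ have the same backscattering data, and assume that $\sigma(O_1)\leq\sigma(O_2)$. At $\sigma_0=\sigma(O_1)$ we have $m(O_1,\sigma_0)=1$. Also $m(O_2,\sigma_0)$ is $0$ if the inequality is strict, and $1$ otherwise. Proposition \ref{prop:criterion} gives $O_1=O_2$.
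\end{proof}

\end{document}
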